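# Balanced-chain set systems of polynomial size

Claude

*Autonomous unpublished manuscript*

**Abstract.** A family of subsets of $[n]$ is a *1-balanced-chain set system* if, for every balanced two-colouring of $[n]$, it contains a maximal chain whose sets all have imbalance at most 1. Fabris, Limaye, Srinivasan and Yehudayoff constructed such systems of size $n^{O(\log n/\log\log n)}$ and left open whether polynomial size is possible. We prove that size $O(n^{13})$ suffices. For a fixed number $q$ of colours, the optimal size is $n^{\Theta(q)}$. It follows that polynomial-size multilinear algebraic branching programs can compute full-rank polynomials, so the min-partition rank method cannot prove superpolynomial lower bounds for this model. The proof iterates the bucket-splitting idea that Håstad, Lagarde and Swernofsky introduced for $d$-Galvin families.

## 1. Introduction

Let $q\ge 2$ divide $n$. A colouring $\chi:[n]\to[q]$ is *equitable* if each colour is used $n/q$ times. A maximal chain
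$$\emptyset=C_0\subset C_1\subset\dots\subset C_n=[n]$$
is *balanced for $\chi$* if, in every $C_t$, the numbers of elements of any two colours differ by at most 1. Let $N_q(n)$ be the least size of a family $\mathcal X\subseteq 2^{[n]}$ that contains a balanced maximal chain for every equitable colouring. Thus $N(n):=N_2(n)$ is the least size of a 1-balanced-chain set system.

The problem of estimating $N(n)$ comes from algebraic complexity. The known lower bounds for multilinear computation use Raz's min-partition rank method, which shows that *full-rank* polynomials (defined in Section 5) are hard. Such polynomials need multilinear formulas of size $n^{\Omega(\log n)}$, yet some of them have polynomial-size multilinear circuits [9, 10]. Multilinear algebraic branching programs (mABPs) lie between these two models. The best known lower bound for them is nearly quadratic [1], and it has been open whether the rank method can give a superpolynomial one.

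### Previous results

Dvir, Malod, Perifel and Yehudayoff [3] constructed polynomial-size mABPs that have full rank for a special family of partitions, the arc-partitions.

Fabris, Limaye, Srinivasan and Yehudayoff [4] introduced balanced-chain set systems and related their size to the power of the rank method against mABPs. They proved
$$\Omega(n^2)\le N(n)\le n^{O(\log n/\log\log n)}.$$

Kush [8] announced a polynomial upper bound in April 2026. He retracted it in May 2026 because of a gap in a lemma on which all the results of that paper depend. To our knowledge, the bounds of [4] are the best previously proved. Our proof uses nothing from [8].

### New results

**Theorem 1.** For even $n$, we have $N(n)=O(n^{13})$. More generally, for every fixed $q\ge2$ and all $n$ divisible by $q$,
$$\Omega_q\big(n^{(q+1)/2}\big)\le N_q(n)\le O_q\big(n^{6q+1}\big).$$

**Theorem 2.** Let $n$ be even and let $\mathbb F$ be a field.

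* **(a)** If $\mathbb F$ is infinite, or $|\mathbb F|\ge4^n$, then some mABP of size $O(n^{13})$ over $\mathbb F$ computes a full-rank polynomial in $x_1,\dots,x_n$. This polynomial has the largest possible rank, $2^{\min(|Y|,|Z|)}$, for every partition $(Y,Z)$ of the variables.
* **(b)** For every $\mathbb F$, some mABP of size $O(n^{13})$ in $x_1,\dots,x_n$ and auxiliary variables $w$ computes a polynomial that has full rank in $x$ over $\mathbb F(w)$.
* **(c)** For every $\mathbb F$, some mABP of size $n^{O(1)}$ over $\mathbb F$ in $x_1,\dots,x_n$ alone computes a polynomial of rank at least $2^{n/2}/(16n^2)$ for every partition with $|Y|=|Z|$.
* **(d)** If $\mathbb F$ is infinite, then for every $b\ge1$ some set-multilinear ABP of size $O(bn^{13})$ computes a full-rank set-multilinear polynomial in $n$ groups of $b$ variables.

By (a), an mABP lower bound that holds for all full-rank polynomials cannot exceed $O(n^{13})$. In particular, full rank cannot separate mABPs from multilinear circuits. The passage from set systems to full-rank programs is due to [4]. We prove Theorem 2 directly to keep the paper self-contained.

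### The idea

Håstad, Lagarde and Swernofsky [6] construct a small family that contains, for every balanced two-colouring, a partition of $[n]$ into $d$ balanced parts. They cut $[n]$ into buckets $B_0,\dots,B_d$, with the two end buckets of half size. In each interior bucket they choose a subset $T_i$ from a list sampled at random in advance. Their parts have the form
$$(B_{i-1}\setminus T_{i-1})\cup T_i .$$
The new parts straddle the old bucket boundaries, so the errors at those boundaries disappear, and each new part depends on only two buckets. A union of $n$ random copies then handles all colourings.

A chain system must contain all prefix unions of the parts, which is a problem that [6] does not treat. To obtain one, we apply the straddling step about $\log_2 n$ times. Each round cuts every interior bucket at one quarter and at three quarters of its length, and then discards the old boundaries. This is the pattern of Chaikin's corner-cutting scheme for curves [2].

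A round halves the bucket size and has to reduce the error only by a factor $\sqrt2$, so a random candidate succeeds with constant probability. Moreover, three consecutive boundaries depend on only three consecutive boundaries of the previous round. A final boundary is therefore determined by its position and two candidate indices per round. With high probability these indices sum to $O(\log n)$, which leaves only polynomially many possibilities. Naming a sample by its index in a shared random list is a standard device in communication complexity; see, for example, [5].

## 2. One round of refinement

Fix $q\ge2$, and put
$$D=q-1,\qquad p=(0.128)^D.$$
Implicit constants may depend on $q$. On a first reading one may take $q=2$ and $D=1$, so that the colours are the numbers $\pm1$.

### Colours as vectors

Take an orthogonal $q\times q$ matrix whose last column has all entries $1/\sqrt q$. Delete that column and multiply by $\sqrt q$. The resulting rows $u_1,\dots,u_q\in\mathbb R^D$ satisfy
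$$\sum_c u_c=0,\qquad \frac1q\sum_c u_cu_c^{\mathsf T}=I,\qquad \langle u_c,u_{c'}\rangle=q\,\mathbf 1_{c=c'}-1.$$

For an equitable colouring $\chi$, put $f(S)=\sum_{x\in S}u_{\chi(x)}$. Then $f(\emptyset)=f([n])=0$. We have $\langle u_c,f(S)\rangle=q|S\cap\chi^{-1}(c)|-|S|$ and $\|u_c\|_2=\sqrt D$. By Cauchy–Schwarz,
$$\Big|\,|S\cap\chi^{-1}(c)|-\frac{|S|}q\Big|\le\|f(S)\|_\infty\qquad\text{for every colour }c. \tag{1}$$

We use the central limit theorem for sampling without replacement, in the following form.

**Fact 3.** Consider a sequence of $q$-coloured sets $U$ of sizes $s\to\infty$, in which the proportion of each colour tends to $1/q$. Order $U$ uniformly at random, and let $U_t$ consist of its first $t$ elements. Suppose that $t_l/s\to x_l$ for $l=1,\dots,k$, where $0<x_1<\dots<x_k<1$. Then the vectors
$$\frac{f(U_{t_l})-(t_l/s)f(U)}{\sqrt s},\qquad l=1,\dots,k,$$
converge jointly in distribution to centred Gaussian vectors. In the limit the $D$ coordinates are independent. Within each coordinate, the covariance of terms $l\le l'$ is $x_l(1-x_{l'})$.

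To derive this form, let $\Sigma$ be the covariance matrix of the colour vector of a uniform element of $U$, so that $\Sigma\to I$. For $t\le t'$, the covariance of $f(U_t)$ and $f(U_{t'})$ is $\frac{t(s-t')}{s-1}\Sigma$. Hoeffding's theorem [7] says that a sum $\sum_l c(l,\pi(l))$, with $\pi$ a uniform permutation, is asymptotically normal if the entries are uniformly bounded and the variance tends to infinity. Apply it to each fixed nonzero linear combination of the coordinates, and use the Cramér–Wold theorem.

### Skeletons

For $j\ge0$, let $m_j=n/2^j$ and define
$$t_{j,0}=0,\qquad t_{j,i}=\big\lfloor (i-\tfrac12)m_j\big\rfloor\quad(1\le i\le 2^j),\qquad t_{j,2^j+1}=n.$$
A *level-$j$ skeleton* is a chain
$$\emptyset=C_{j,0}\subseteq C_{j,1}\subseteq\dots\subseteq C_{j,2^j+1}=[n],\qquad |C_{j,i}|=t_{j,i}.$$
A set $S$ is *$j$-good* for $\chi$ if $\|f(S)\|_\infty\le\frac12\sqrt{m_j}$. A level-$j$ skeleton is *good* if all its sets are $j$-good.

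For $0\le i\le2^j$, a *$(j,i)$-gap* is a pair of sets $A\subseteq B\subseteq[n]$ with $|A|=t_{j,i}$ and $|B|=t_{j,i+1}$. The definitions give
$$t_{j,i}\le t_{j+1,2i}\le t_{j+1,2i+1}\le t_{j,i+1}.$$
An ordering of $B\setminus A$ therefore defines a *refinement* $(A',B')$ of the gap: add initial segments of the ordering to $A$ to obtain
$$A\subseteq A'\subseteq B'\subseteq B,\qquad |A'|=t_{j+1,2i},\quad |B'|=t_{j+1,2i+1}.$$

There are two kinds of gap.

* **Interior gaps** have $0<i<2^j$. Here $|B\setminus A|=m_j+O(1)$, and the two initial segments have lengths $m_j/4+O(1)$ and $3m_j/4+O(1)$.
* **End gaps** have $i=0$ or $i=2^j$. Here $|B\setminus A|=m_j/2+O(1)$. One of the new sets is $\emptyset$ or $[n]$. The other uses an initial segment of length $m_j/4+O(1)$.

Refining every gap of a level-$j$ skeleton, and keeping only the sets $A',B'$, gives a level-$(j+1)$ skeleton.

**Lemma 4.** There is $M=M(q)$ with the following property. Let $\chi$ be equitable, let $m_j\ge M$, and let $(A,B)$ be a $(j,i)$-gap with both sets $j$-good. For a uniformly random ordering of $B\setminus A$, the probability that $A'$ and $B'$ are both $(j+1)$-good is at least $p$.

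*Proof.* Otherwise there is a sequence of counterexamples with $m=m_j\to\infty$. Pass to a subsequence in which all gaps are of the same kind and
$$f(A)/\sqrt m\to\boldsymbol\alpha,\qquad f(B)/\sqrt m\to\boldsymbol\beta,\qquad \boldsymbol\alpha,\boldsymbol\beta\in[-\tfrac12,\tfrac12]^D.$$
By (1), the colour proportions in $B\setminus A$ tend to $1/q$, so Fact 3 applies.

Put $h=1/(2\sqrt2)$. Success means that every coordinate of $f(A')/\sqrt m$ and of $f(B')/\sqrt m$ lies in $[-h,h]$. By Fact 3, the probability of success converges to a product of $D$ Gaussian probabilities, one for each coordinate. We show that each factor exceeds $0.128$, which is a contradiction. Let $\alpha,\beta$ be the entries of $\boldsymbol\alpha,\boldsymbol\beta$ in a given coordinate.

*Interior gaps.* The limiting pair has mean and covariance matrix
$$(\mu_1,\mu_2)=\Big(\frac{3\alpha+\beta}4,\frac{\alpha+3\beta}4\Big),\qquad \frac1{16}\begin{pmatrix}3&1\\1&3\end{pmatrix}.$$
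Its density is $\frac{2\sqrt2}{\pi}\exp(-Q(x-\mu_1,y-\mu_2))$, where
$$Q(x,y)=3x^2-2xy+3y^2=(x+y)^2+2(x-y)^2.$$
We have
$$Q(\mu_1,\mu_2)=(\alpha+\beta)^2+\tfrac12(\alpha-\beta)^2\le2\alpha^2+2\beta^2\le1.$$
The square $[-h,h]^2$ has area $1/2$. The average of $Q(x-\mu_1,y-\mu_2)$ over this square is $2h^2+Q(\mu_1,\mu_2)\le 5/4$. By Jensen's inequality, the square has probability at least
$$\frac12\cdot\frac{2\sqrt2}\pi\, e^{-5/4}=0.1289\ldots>0.128.$$

*End gaps.* The new set $\emptyset$ or $[n]$ is always good. One of $\alpha,\beta$ is zero, so the limit for the other new set has mean $\mu=(\alpha+\beta)/2\in[-\frac14,\frac14]$ and variance $1/8$. Its density is $\frac2{\sqrt\pi}e^{-4(x-\mu)^2}$. By Jensen's inequality, $[-h,h]$ has probability at least
$$2h\cdot\frac2{\sqrt\pi}\,e^{-4(h^2/3+\mu^2)}\ge\sqrt{2/\pi}\;e^{-5/12}>\frac12.\qquad\blacksquare$$

Increase $M$, if necessary, so that $M\ge1$ and
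$$\frac{m-1}q-\sqrt m\ge1\qquad\text{for all }m\ge M. \tag{2}$$

## 3. A small random family containing a good skeleton

Let $n$ be sufficiently large in terms of $q$, and let $J$ be the largest integer with $m_J\ge M$. Then $M\le m_J<2M$ and $2^J\le n$. Also $J\to\infty$ as $n\to\infty$.

### Windows

For $0\le i<2^j$, a *$(j,i)$-window* is a triple $A\subseteq B\subseteq C$ of sets of sizes $t_{j,i}$, $t_{j,i+1}$, $t_{j,i+2}$. A level-$j$ skeleton has $2^j$ windows,
$$W_{j,i}=(C_{j,i},C_{j,i+1},C_{j,i+2}).$$

Refining the two gaps of a $(j,i)$-window produces four nested sets, of sizes $t_{j+1,2i},\dots,t_{j+1,2i+3}$. The first three form a $(j+1,2i)$-window, which we call the *left child*. The last three form a $(j+1,2i+1)$-window, the *right child*.

Consequently, when a whole skeleton is refined, **the windows $W_{j+1,2i}$ and $W_{j+1,2i+1}$ are determined by $W_{j,i}$ and the orderings chosen in its two gaps.**

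### The construction

The following random choices are independent, and none of them depends on a colouring.

* Choose a uniform set $R\subseteq[n]$ of size $\lfloor n/2\rfloor$.
* For all $0\le j<J$, $0\le i\le2^j$ and $a\ge1$, choose a uniform permutation $\pi_{j,i,a}$ of $[t_{j,i+1}-t_{j,i}]$.

For any $(j,i)$-gap $(A,B)$, list $B\setminus A$ in increasing order and permute the list by $\pi_{j,i,a}$. We call the resulting refinement *candidate $a$* for that gap.

A *code* consists of $J$ left/right choices and $2J$ positive integers $a_0,a'_0,\dots,a_{J-1},a'_{J-1}$. It defines a level-$J$ window as follows. Start from the $(0,0)$-window $(\emptyset,R,[n])$. At step $j$, refine the first gap of the current window by candidate $a_j$ and the second by candidate $a'_j$. Then move to the prescribed child.

The *cost* of a code is $\sum_j(a_j+a'_j)$. Put
$$\Lambda=4.2\,J/p,$$
and let $\mathcal W$ be the set of windows defined by codes of cost at most $\Lambda$.

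**Lemma 5.** For every outcome of the random choices, $|\mathcal W|\le n^{6q}$.

*Proof.* The number of $2J$-tuples of positive integers with sum at most $\Lambda$ is
$$\binom{\lfloor\Lambda\rfloor}{2J}\le\Big(\frac{e\Lambda}{2J}\Big)^{2J}=\Big(\frac{2.1e}{p}\Big)^{2J}.$$
Moreover,
$$(2.1e/p)^2\le32.6\cdot(61.1)^D\le2^{11}\cdot64^{D-1}=2^{6D+5}.$$
There are $2^J$ sequences of left/right choices. Hence $|\mathcal W|\le2^{(6D+6)J}\le n^{6q}$. $\blacksquare$

**Lemma 6.** Fix an equitable colouring $\chi$. With probability at least $2^{-D}$, there is a good level-$J$ skeleton all of whose windows lie in $\mathcal W$.

*Proof.* By symmetry, the probability that $R$ is $0$-good does not depend on $\chi$. By Fact 3, it tends to $\Pr(|G|\le1)^D>(2/3)^D$, where $G$ is a standard normal variable. So it is at least $(2/3)^D$ for large $n$.

Condition on a $0$-good value of $R$. Then $(\emptyset,R,[n])$ is a good level-0 skeleton. We construct good skeletons at levels $1,\dots,J$ in turn. Given the level-$j$ skeleton, let $g_{j,i}$ be the least $a$ such that candidate $a$ for its $i$-th gap consists of two $(j+1)$-good sets. Refine each gap by that candidate.

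Let $\mathcal H_j$ be the $\sigma$-field generated by $R$ and the permutations at levels less than $j$. The level-$j$ skeleton is determined by $\mathcal H_j$. The permutations at level $j$ are independent of $\mathcal H_j$ and of one another. Hence, conditionally on $\mathcal H_j$, the variables $g_{j,0},\dots,g_{j,2^j}$ are independent and geometric. Lemma 4 applies to every gap with two good sets, so their success probabilities are at least $p$ whatever the history. In particular, the construction is well defined almost surely.

Let $\theta=11/21$ and $z=(1-\theta p)^{-1}>1$. A geometric variable $g\in\{1,2,\dots\}$ with success probability at least $p$ satisfies
$$\mathbb E\,z^g\le\frac{pz}{1-(1-p)z}=\frac1{1-\theta}=2.1. \tag{3}$$

Fix $0\le i<2^J$, and put $i_j=\lfloor i/2^{J-j}\rfloor$. These indices are deterministic. The window $W_{J,i}$ is defined by the code that passes through $W_{0,i_0},W_{1,i_1},\dots,W_{J,i_J}$ and uses the candidates $g_{j,i_j}$ and $g_{j,i_j+1}$ at step $j$. This code has cost
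$$L_i=\sum_{j=0}^{J-1}(g_{j,i_j}+g_{j,i_j+1}).$$
Conditioning successively on $\mathcal H_{J-1},\dots,\mathcal H_0$ and applying (3) gives $\mathbb E\,z^{L_i}\le(2.1)^{2J}$. By Markov's inequality,
$$\Pr(L_i>\Lambda)\le(2.1)^{2J}(1-\theta p)^\Lambda\le\big(4.41\,e^{-2.2}\big)^J\le(0.49)^J.$$

By a union bound over the $2^J$ values of $i$, all windows of the final skeleton lie in $\mathcal W$ with conditional probability at least $1-(0.98)^J$. The overall probability is therefore at least $(2/3)^D(1-0.98^J)$, which exceeds $2^{-D}$ for large $n$. $\blacksquare$

## 4. Proof of Theorem 1

For $A\subseteq C\subseteq[n]$, the *cube* $[A,C]$ is the family $\{S:A\subseteq S\subseteq C\}$. Its *dimension* is $|C\setminus A|$. We prove a slightly stronger form of the upper bound.

**Proposition 7.** For every $n$ divisible by $q$, there is a collection $\mathcal Q$ of $O_q(n^{6q+1})$ cubes, each of dimension $O_q(1)$, with the following property. For every equitable colouring there is a chain
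$$\emptyset=S_0\subset S_1\subset\dots\subset S_{n/q}=[n]$$
such that, for each $r$, the difference $S_r\setminus S_{r-1}$ has exactly one element of each colour, and $S_{r-1}$ and $S_r$ lie in a common cube of $\mathcal Q$.

*Proof.* For bounded $n$, use the single cube $[\emptyset,[n]]$. For large $n$, let $\mathcal W^*$ be the union of $T=2^Dqn$ independent copies of $\mathcal W$.

There are at most $q^n$ equitable colourings. By Lemma 6, the probability that one of them has no good level-$J$ skeleton with all windows in $\mathcal W^*$ is at most
$$q^n(1-2^{-D})^T\le(qe^{-q})^n\le2^{-n}.$$
Fix an outcome for which every equitable colouring has such a skeleton, and put
$$\mathcal Q=\{[A,C]:(A,B,C)\in\mathcal W^*\}.$$
By Lemma 5, $|\mathcal Q|\le Tn^{6q}$. Each cube has dimension at most $2m_J+1\le4M+1$.

Now fix an equitable colouring and a corresponding skeleton. Write $C_i=C_{J,i}$, $t_i=t_{J,i}$ and $m=m_J$. For $0\le i\le2^J$, we find a set $E_i$ with $C_i\subseteq E_i\subseteq C_{i+1}$ that has equally many elements of every colour.

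Take $E_0=\emptyset$ and $E_{2^J}=[n]$. For $0<i<2^J$ we have $t_{i+1}-t_i\ge m-1$. So by (2) there is an integer $s$ with
$$\frac{t_i}q+\frac{\sqrt m}2\le s\le\frac{t_{i+1}}q-\frac{\sqrt m}2.$$
The skeleton is good, so by (1) the set $C_i$ has at most $s$ elements of each colour, and $C_{i+1}$ has at least $s$. We can therefore choose $E_i$ between them with exactly $s$ elements of each colour.

For $0\le i<2^J$, we now have
$$C_i\subseteq E_i\subseteq C_{i+1}\subseteq E_{i+1}\subseteq C_{i+2}.$$
The set $E_{i+1}\setminus E_i$ has equally many elements of each colour. Pass from $E_i$ to $E_{i+1}$ by repeatedly adding $q$ elements, one of each colour. All the sets visited, including $E_i$ and $E_{i+1}$, lie in the cube $[C_i,C_{i+2}]\in\mathcal Q$. Concatenating these chains proves the proposition. $\blacksquare$

**Upper bound in Theorem 1.** Let $\mathcal X$ be the union of the cubes in $\mathcal Q$. Then $|\mathcal X|=O_q(n^{6q+1})$. Given an equitable colouring, extend the chain from Proposition 7 arbitrarily to a maximal chain. Every set between $S_{r-1}$ and $S_r$ lies in their common cube, and it has $r-1$ or $r$ elements of each colour. So the maximal chain lies in $\mathcal X$ and is balanced.

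**Lower bound in Theorem 1.** Let $t\in[n/3,2n/3]$ be divisible by $q$. The set of size $t$ in a balanced chain has exactly $t/q$ elements of each colour. For a fixed $t$-set and a uniformly random equitable colouring, this event has probability
$$\frac{t!}{((t/q)!)^q}\cdot\frac{(n-t)!}{(((n-t)/q)!)^q}\cdot\frac{((n/q)!)^q}{n!}=O_q\big(n^{-(q-1)/2}\big),$$
by Stirling's formula. The family must therefore contain $\Omega_q(n^{(q-1)/2})$ sets of each of $\Omega_q(n)$ sizes. This completes the proof of Theorem 1. $\blacksquare$

Only the permutations $\pi_{j,i,a}$ with $a\le\Lambda$ are needed to list $\mathcal W$. For fixed $q$, the proof thus gives a randomized polynomial-time construction with exponentially small failure probability.

## 5. Full-rank polynomials with small branching programs

An *algebraic branching program* (ABP) is a directed acyclic graph with a source and a sink, whose edges are labelled by affine linear forms. It computes the sum, over all source–sink paths, of the product of the labels on the path. Its *size* is the number of vertices plus the number of edges. It is an *mABP* if no variable occurs in two labels on the same source–sink path.

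Let $P$ be a multilinear polynomial in $n$ variables, and let $(Y,Z)$ be a partition of the variables. The matrix $M_{Y,Z}(P)$ has rows indexed by the multilinear monomials in $Y$ and columns indexed by those in $Z$. Each entry is the coefficient in $P$ of the product of the two monomials. The *rank of $P$ for $(Y,Z)$* is the rank of this matrix. We say that $P$ has *full rank* if this rank is $2^{n/2}$ whenever $|Y|=|Z|$.

In the set-multilinear setting there are $n$ groups of variables $\{x_{u,1},\dots,x_{u,b}\}$. Each label is a homogeneous linear form in one group, and each source–sink path uses every group exactly once. One partitions the groups, and indexes rows and columns by monomials with one variable from each group on that side. Full rank means rank $b^{n/2}$ for every partition of the groups into two equal parts.

### Proof of Theorem 2

Take $\mathcal Q$ from Proposition 7 with $q=2$. Define a directed graph $\Gamma$ whose vertices are the sets of even size that lie in some cube of $\mathcal Q$. Include an edge $e:S\to S\cup\{u,v\}$, for distinct $u,v\notin S$, whenever both sets lie in a common cube. The cubes have bounded dimension, so $\Gamma$ has $O(n^{13})$ vertices and edges.

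Give each such edge a new variable $w_e$, and put $\ell_e=x_u+x_v$. Define
$$P(x,w)=\sum_{\gamma}\ \prod_{e\in\gamma}w_e\ell_e,$$
where $\gamma$ ranges over the paths from $\emptyset$ to $[n]$ in $\Gamma$.

**Part (b).** Replace each edge by two consecutive edges labelled $w_e$ and $\ell_e$. The pairs added along a path are disjoint, so this is an mABP of size $O(n^{13})$ computing $P$.

Fix $(Y,Z)$ with $|Y|=|Z|$, and let $\Delta_{Y,Z}(w)=\det M_{Y,Z}(P)\in\mathbb F[w]$. By Proposition 7, there is a path $\gamma$ on which every edge adds one element of $Y$ and one of $Z$. Set $w_e=1$ on $\gamma$ and $w_e=0$ elsewhere. Then $P$ becomes
$$\prod_{r=1}^{n/2}(y_r+z_r)$$
for some enumerations of $Y$ and $Z$. The matrix of this product is a permutation matrix. Hence $\Delta_{Y,Z}$ is a nonzero polynomial, and $P$ has full rank over $\mathbb F(w)$.

**Part (a).** Each $\Delta_{Y,Z}$ has degree at most $(n/2)2^{n/2}$. Their product is therefore a nonzero polynomial of degree at most $(n/2)2^{3n/2}<4^n$. Since $|\mathbb F|\ge4^n$, this product is nonzero at some point $w^*$ with coordinates in $\mathbb F$. The graph $\Gamma$ with labels $w^*_e\ell_e$ is then an mABP computing the full-rank polynomial $P(x,w^*)$.

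For unequal partitions, note that moving one variable across a partition changes the rank by a factor of at most 2. Indeed, the matrices before and after the move have the forms
$$\begin{pmatrix}M_0&M_1\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}M_0\\M_1\end{pmatrix},$$
and both ranks lie between $\max_i\operatorname{rank}M_i$ and twice that number. A partition with $|Y|\le|Z|$ is $n/2-|Y|$ moves away from an equal partition. Its rank is therefore at least $2^{|Y|}$, which is the number of rows.

**Part (c).** By (a), we may assume that $\mathbb F$ is finite. Let $r$ be the least even integer with $2^r\ge2n$, so that $2^r<8n$. We may also assume $n>r$, since otherwise the claimed rank bound is less than 1.

Let $\mathbb K$ be the extension of $\mathbb F$ of degree $2n$, with basis $\beta_1,\dots,\beta_{2n}$. Apply (a) over $\mathbb K$ to the first $n-r$ variables. Write the resulting polynomial as
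$$P^*=\sum_{l=1}^{2n}\beta_lP_l,$$
where each $P_l$ has coefficients in $\mathbb F$.

Each $P_l$ has a polynomial-size mABP over $\mathbb F$. To obtain it, replace every vertex by $2n$ copies, and replace every label by the $2n\times2n$ matrix of linear forms that represents multiplication by that label. Add constant edges to supply the coordinates of $1$ at the source and to select coordinate $l$ at the sink. No edge acquires a new variable, so the program remains an mABP.

Choose distinct multilinear monomials $\nu_1,\dots,\nu_{2n}$ in the last $r$ variables, and put $H=\sum_l\nu_lP_l$. This polynomial also has a polynomial-size mABP over $\mathbb F$.

Let $|Y|=|Z|=n/2$, and let $(Y',Z')$ be the induced partition of the first $n-r$ variables. Both of its sides have size at least $n/2-r$. Each $M_{Y',Z'}(P_l)$ is a submatrix of $M_{Y,Z}(H)$, and rank is unchanged by field extension. Thus
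$$2^{n/2-r}\le\operatorname{rank}M_{Y',Z'}(P^*)\le\sum_l\operatorname{rank}M_{Y',Z'}(P_l)\le2n\operatorname{rank}M_{Y,Z}(H).$$
Since $2^r<8n$, this gives $\operatorname{rank}M_{Y,Z}(H)\ge2^{n/2}/(16n^2)$.

**Part (d).** In the definition of $P$, replace $\ell_e$ by $\sum_{a=1}^b x_{u,a}x_{v,a}$. This sum is computed by $b$ parallel paths of length two, so the total size is $O(bn^{13})$.

For an equal partition of the groups, the substitution used in (b) turns the coefficient matrix into a permutation matrix of order $b^{n/2}$. Hence each of the finitely many determinants is a nonzero polynomial in $w$. Since $\mathbb F$ is infinite, some assignment to $w$ makes all of them nonzero. Absorbing these constants into the labels gives the required set-multilinear ABP. $\blacksquare$

## 6. Remaining questions

Together with [4], Theorem 1 gives $\Omega(n^2)\le N(n)\le O(n^{13})$. We have not optimized the exponent, and its true value is open. Our construction is randomized, and we do not know a deterministic polynomial-time one. Finally, it remains open whether mABPs are superpolynomially weaker than multilinear circuits. Theorem 2 shows that a proof would need more than lower bounds on the ranks of the hard polynomial under partitions of its variables.
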